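\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\idm}{\mathfrak{m}}
\newcommand{\idq}{\mathfrak{q}}
\newcommand{\idx}{\mathfrak{x}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Horikawa surfaces in characteristic two]
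{The two deformation types of Horikawa surfaces meet in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Complex Horikawa surfaces with $K^2$ divisible by eight come in two deformation types. I prove that the two types have common smooth reductions in characteristic two, and describe the versal deformation where they meet. It follows that simply connected surfaces over $\QQ$ with the same good reduction need not be homotopy equivalent.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{Horikawa surface} is a minimal surface of general type for which Noether's inequality is an equality, $K^2=2p_g-4$. Over the complex numbers, $K^2$ determines the deformation type, with one series of exceptions: For $K^2=8r-8$ there are two types. Type I contains the double coverings of $\PP^1\times\PP^1$, and type II contains the double coverings of the Hirzebruch surface $\FF_{2r}$. If $r$ is even, the two types are not even homotopy equivalent. This is a basic example of a disconnected moduli space.

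Moduli spaces are defined over the integers, however, and this raises two questions. Do the two types remain separated in all characteristics? And does the reduction of a simply connected surface at a good prime determine its topology? The answer to both questions is no:

\begin{maintheorem}
For each $r\geq 2$ there are two smooth projective families of surfaces over $\ZZ_{(2)}$ with the same closed fiber, whose generic fibers are Horikawa surfaces with $K^2=8r-8$, one of type I and one of type II. For $r$ even, the two complex fibers are simply connected and not homotopy equivalent.
\end{maintheorem}

Consequently, any two complex Horikawa surfaces with the same $K^2$ are deformation equivalent over $\ZZ$. The examples are explicit, but they are not exceptional. We shall see that \emph{every} smooth surface in characteristic two given by an equation of type II lifts to both types. For the general such surface and $r\geq 3$, the versal deformation has exactly $2^{r-1}$ irreducible components. They are formally smooth over the Witt vectors, they coincide modulo two, and only one of them has type II. The prime two cannot be replaced: At odd primes, the reduction does determine the homeomorphism type of a simply connected surface.

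The complex classification is due to Horikawa \cite{Horikawa}. Liedtke \cite{Liedtke 2008}, \cite{Liedtke 2013} extended it to positive characteristics, described the moduli spaces, and showed that Horikawa surfaces lift to characteristic zero. As far as I know, it was not known whether one surface can have liftings of both types. Rana and Rollenske \cite{Rana; Rollenske} connected the two types over $\CC$ for $r\geq 3$, by passing through nonnormal stable surfaces. Here all fibers are smooth. I make no claim about Horikawa's question whether the two types are diffeomorphic for odd $r$.

There are earlier examples where algebraic data fail to determine a complex variety. Serre \cite{Serre} found conjugate varieties that are not homeomorphic, which cannot happen for two simply connected surfaces. Li \cite{Li} found a threefold having liftings with different Hodge numbers. It is also known that the $p$-th power of an invertible sheaf may lift while the sheaf itself does not, see \cite{Berthelot; Ogus} and \cite{Maulik; Poonen}. For even $r$, this happens here to a square root of the canonical sheaf.

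The proof rests on the fact that the structure sheaf of a double covering need not split if $2$ is not a unit. Besides the extension class $\xi$ that deforms $\FF_{2r}$, there is a second extension class $q$. In first approximation, the obstructions read $\xi=q^2$ and $2q+aq^2=0$. If $2$ is invertible, the only solution near the origin is $q=0$. Over the $2$-adic numbers there are more, and they correspond to the fixed vectors of a Frobenius operator. To handle surfaces without nonzero fixed vectors, I first deform in characteristic two and then lift, following the strategy of Mumford, Norman and Oort for abelian varieties \cite{Norman; Oort}.

\section{Horikawa surfaces via gluing}

Throughout, $r\geq 2$ is a fixed integer. In this section I set up equations that work over any ring $A$. Put
$$
H_n(A)=At^{-1}\oplus\ldots\oplus At^{1-n}\subset A[t,t^{-1}].
$$
This is the \v{C}ech cohomology group $H^1(\PP^1_A,\O(-n))$. Given a Laurent polynomial $g$, let $[g]_+\in A[t]$ be its polynomial part, $[g]_n$ its component in $H_n(A)$, and $\deg(g)$ the largest exponent of $t$ occurring in it.

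\begin{definition}
A \emph{Horikawa datum} over $A$ consists of elements $\xi\in H_{2r}(A)$ and $q\in H_r(A)$, together with polynomials $h=\sum_{j=0}^3h_jx^j$ and $f=\sum_{j=0}^6f_jx^j$ with $h_j,f_j\in A[t]$, such that the coefficients of
$$
\tilde h(x)=h(x+\xi)+2q\quad\text{and}\quad \tilde f(x)=f(x+\xi)-qh(x+\xi)-q^2
$$
satisfy
\begin{equation}
\label{degrees}
\deg(\tilde h_j)\leq (2j-1)r\quad\text{and}\quad \deg(\tilde f_j)\leq (2j-2)r.
\end{equation}
\end{definition}

Such a datum defines a scheme as follows. Let $x,y,z$ be variables of weights $1,1,3$, and let $V\subset\PP(1,1,3)\times\Spec A[t]$ be the zero scheme of
$$
\Phi=z^2+z\sum h_jx^jy^{3-j}-\sum f_jx^jy^{6-j}.
$$
Make the substitution
\begin{equation}
\label{gluing}
t'=t^{-1},\quad x'=t^{2r}(x-\xi y),\quad y'=y,\quad z'=t^r(z-qy^3).
\end{equation}
Then $\Phi'=t^{2r}\Phi$ has the same shape as $\Phi$ in the new variables, with coefficients $t^{(1-2j)r}\tilde h_j$ and $t^{(2-2j)r}\tilde f_j$. Condition (\ref{degrees}) says precisely that these lie in $A[t']$. So $\Phi'$ defines a scheme $V'$ over $A[t']$, and (\ref{gluing}) glues $V$ and $V'$ to a family of genus two curves
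$$
\pi:X\lra\PP^1_A.
$$
Forgetting $z$, we see that $X$ is a finite flat double covering of a $\PP^1$-bundle over $\PP^1_A$. Hence $X$ is flat and projective over $A$. The construction commutes with base change.

The sheaves $\O(1)$ on $V$ and $V'$ glue to an invertible sheaf $\shL$. The direct image $\pi_*\shL$ has the local bases $y,x$ and $y,x'$. So there is an extension
\begin{equation}
\label{extension}
0\lra\O_{\PP^1}\lra\pi_*\shL\lra\O_{\PP^1}(2r)\lra 0,
\end{equation}
whose class is $\xi$ up to sign, and the $\PP^1$-bundle in question is $\PP(\pi_*\shL)$.

\begin{proposition}
\label{canonical}
We have $\omega_{X/A}\simeq\shL\otimes\pi^*\O(r-2)$. If $A$ is a field and $X$ is smooth, then $X$ is a Horikawa surface with $K^2=8r-8$ and $p_g=4r-2$. For $\xi\neq 0$, its canonical image is a smooth scroll $\FF_d$ with $d\leq 2r-2$. For $\xi=0$, it is the scroll $\FF_{2r}$ if $r\geq 3$, and the cone over the rational normal quartic if $r=2$.
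\end{proposition}

\begin{proof}
On the chart $y=1$ of $V$, the dualizing sheaf is generated by the residue $\eta$ of $dt\wedge dx\wedge dz/\Phi$. Passing to the chart $x=1$ turns $\eta$ into $-y$ times the corresponding generator. Hence $\eta\mapsto y$ identifies $\omega_{V/A}$ with $\O_V(1)$. The same holds on $V'$, and (\ref{gluing}) gives $\eta'=-t^{r-2}\eta$. This proves the formula.

Over a field, $\shE=\pi_*\omega_X$ is therefore an extension of $\O(3r-2)$ by $\O(r-2)$. It is globally generated, with $\deg(\shE)=4r-4$ and $h^0(\shE)=4r-2$. Since $\omega_X$ is the preimage of the tautological sheaf under the double covering $X\to\PP(\shE)$, it is nef with $K^2=8r-8$. Write $\shE=\O(n)\oplus\O(n+d)$ with $d\geq 0$. Then $d$ is even and $n+d\geq 2r-2>r-2$, so the map $\O(n+d)\to\O(3r-2)$ is nonzero. Thus $d\leq 2r$, with equality if and only if (\ref{extension}) splits. Finally, $n>0$ unless $r=2$ and $d=4$.
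\end{proof}

Let me state the part of the complex classification that we shall use.

\begin{theorem}[Horikawa \cite{Horikawa}]
\label{classification}
Complex Horikawa surfaces are simply connected. For fixed $K^2$ not divisible by eight, they form a single deformation type. For $K^2=8r-8$ they form exactly two deformation types. The first consists of the surfaces whose canonical image is a smooth scroll $\FF_d$ with $d\leq 2r-2$, and the second consists of all others.
\end{theorem}

I call these surfaces of \emph{type I} and \emph{type II}, and use the same terms over any field of characteristic zero. By Proposition \ref{canonical}, a smooth surface given by a Horikawa datum in characteristic zero has type II if and only if $\xi=0$.

\section{Two surfaces with the same reduction}
\label{examples}

We now write down a single family containing both types. Its base ring is
$$
A=\ZZ_{(2)}[e]/(e^2-2e).
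$$
This is a local ring with residue field $\ZZ/2\ZZ$. The spectrum consists of two copies of $\Spec(\ZZ_{(2)})$, given by $e=0$ and $e=2$, which meet at the closed point. Let $m=\lfloor r/2\rfloor$, and set
\begin{gather*}
q=et^{-m},\qquad \xi=-2et^{-2m},\\
h=t^mx,\qquad f=x+x^5+tx^6+t^{10r-1}(x-\xi)^6.
\end{gather*}

\begin{proposition}
\label{explicit}
This is a Horikawa datum, and the resulting scheme $X$ is smooth over $A$. The generic fiber of the family over $e=0$ has type II, and that of the family over $e=2$ has type I.
\end{proposition}

\begin{proof}
We have $1\leq m\leq r-1$, so $q\in H_r(A)$ and $\xi\in H_{2r}(A)$. Moreover, $f$ is a polynomial in $t$, because $12m\leq 10r-1$. Clearly $\tilde h=t^mx$, which satisfies (\ref{degrees}). Using
$$
\xi-qt^m\xi-q^2=(e^2-2e)t^{-2m}=0,
$$
we get
$$
\tilde f=(1-e)x+(x+\xi)^5+t(x+\xi)^6+t^{10r-1}x^6.
$$
The constant coefficient $\xi^5+t\xi^6$ has degree at most $-10m\leq -2r$. The coefficients of $x,\ldots,x^5$ have degree at most zero, and that of $x^6$ has degree $10r-1$. So (\ref{degrees}) holds.

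Since $X$ is flat and proper over a local ring, it suffices to check smoothness on the closed fiber. There we have
\begin{align*}
\Phi&=z^2+t^mxy^2z+xy^5+x^5y+(t+t^{10r-1})x^6,\\
\Phi'&=z'^2+t'^{\,r-m}x'y^2z'+x'y^5+t'^{\,8r}x'^5y+(t'+t'^{\,10r-1})x'^6.
\end{align*}
Consider a singular point on the chart $y=1$ of $V$. Then $\Phi_z=t^mx$ and $\Phi_x=t^mz+1+x^4$ vanish. If $x=0$, the equation gives $z=0$, so $\Phi_x=1$. Hence we must have $t=0$, which forces $x=1$ and $z=0$. But then $\Phi_t=1$, contradiction. At the points of $V$ with $y=0$ and $x=1$, we have $\Phi_y=1$. It remains to look at the fiber $t'=0$. Here $\Phi'_{x'}=1$ on the chart $y=1$, and $\Phi'_{t'}=1$ at the point with $y=0$ and $x'=1$. So $X$ is smooth.

For $e=0$ we have $\xi=0$, whereas $e=2$ gives $\xi=-4t^{-2m}$. Now apply Proposition \ref{canonical}.
\end{proof}

\section{Which deformations do special surfaces have?}

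To explain the preceding example, we shall compute all deformations of surfaces like its closed fiber. Let $k$ be an algebraically closed field of characteristic $p>0$, and $W$ its ring of Witt vectors.

\begin{definition}
A \emph{special Horikawa surface} is a smooth $k$-surface given by a Horikawa datum with $\xi=q=0$.
\end{definition}

In other words, it is a smooth double covering of $\FF_{2r}$ with affine equation
\begin{equation}
\label{special}
z^2+(\bar a_1x+\bar a_2x^2+\bar a_3x^3)z=\bar b_1x+\ldots+\bar b_6x^6,
\end{equation}
where $\bar a_j,\bar b_j\in k[t]$ have degree at most $(2j-1)r$ and $(2j-2)r$. The constant $\bar b_1$ is nonzero, for otherwise the surface would be singular along $x=z=0$. Inseparable coverings are allowed.

Fix such a surface $X$. The first step is to solve the conditions (\ref{degrees}) as far as possible. For given $\xi$ and $q$ over a ring $A$, let $\idx,\idq\subset A$ be the ideals generated by their respective coefficients. Put $a_j=[\tilde h_j]_+$ and $b_j=[\tilde f_j]_+$.

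\begin{lemma}
\label{equations}
Horikawa data over $A$ correspond bijectively to tuples
$$
(\xi,q,a_1,a_2,a_3,b_1,\ldots,b_6),\qquad \deg(a_j)\leq(2j-1)r,\quad \deg(b_j)\leq(2j-2)r,
$$
satisfying $[\tilde h_0]_r=0$ and $[\tilde f_0]_{2r}=0$. These are universal polynomial equations in the coefficients of the tuple, and
\begin{align*}
[\tilde h_0]_r&\equiv 2q+[a_1\xi]_r \mod \idx^2,\\
[\tilde f_0]_{2r}&\equiv b_1\xi-q^2 \mod \idx(\idx+\idq).
\end{align*}
\end{lemma}

\begin{proof}
Since $q$ and $q^2$ have no polynomial part, we have
\begin{align*}
a_j&=h_j+\Bigl[\sum_{i>j}\tbinom ij h_i\xi^{i-j}\Bigr]_+,\\
b_j&=f_j+\Bigl[\sum_{i>j}\tbinom ij f_i\xi^{i-j}-q\sum_{i\geq j}\tbinom ij h_i\xi^{i-j}\Bigr]_+.
\end{align*}
By descending induction on $j$, arbitrary polynomials $a_j,b_j$ come from unique polynomials $h_j,f_j$. These are given by universal formulas, with $h_j\equiv a_j$ modulo $\idx$ and $f_j\equiv b_j$ modulo $\idx+\idq$.

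For $j\geq 1$, the bounds in (\ref{degrees}) are nonnegative, so they only restrict the degrees of $a_j$ and $b_j$. For $j=0$, they mean that $a_0$, $b_0$, $[\tilde h_0]_r$ and $[\tilde f_0]_{2r}$ vanish. Suppose $a_0=b_0=0$, and recall that
$$
\tilde h_0=2q+h(\xi)\quad\text{and}\quad \tilde f_0=f(\xi)-qh(\xi)-q^2.
$$
The polynomials $h_0,f_0$ have no component in $H_n(A)$. Furthermore, $h(\xi)\equiv 0$ modulo $\idx$, and $q^2\in H_{2r}(A)$, and $b_1$ is a constant. The congruences follow.
\end{proof}

Let $S$ be the complete local ring, at the point $(\bar a_j,\bar b_j)$, of the affine space over $W$ whose coordinates are the coefficients of $a_1,a_2,a_3,b_1,\ldots,b_6$. This is a power series ring over $W$, and $b_1\in S$ is a unit. Adjoin the coefficients of $\xi$ and $q$ as formal variables, and let $R$ be the quotient of $S[[\xi,q]]$ by the equations in Lemma \ref{equations}. Then $R$ carries a Horikawa datum, hence a smooth projective family with closed fiber $X$.

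\begin{proposition}
\label{ring}
We have $R=S[[q]]/(\Theta)$, where $\Theta\in H_r(S[[q]])$ is a system of $r-1$ power series in $r-1$ variables with
$$
\Theta\equiv 2q+b_1^{-1}[a_1q^2]_r\mod\idq^3.
$$
The element $\xi$ is given by power series in $q$ satisfying $\xi\equiv b_1^{-1}q^2$ modulo $\idq^3$.
\end{proposition}

\begin{proof}
The equation $[\tilde f_0]_{2r}=0$ has the form $M\xi=q^2$, for a square matrix $M$ that is congruent to the scalar $b_1$ modulo $\idx+\idq$. By the formal Implicit Function Theorem we can solve it for $\xi$, and the solution satisfies the stated congruence. Now substitute this into $[\tilde h_0]_r$.
\end{proof}

\begin{proposition}
\label{versal}
For $r\geq 3$, the family over $R$ is a versal deformation of $X$.
\end{proposition}

\begin{proof}
Let $B\to A$ be a surjection of local Artin $W$-algebras with residue field $k$, whose kernel $I$ is annihilated by the maximal ideal. Let $Y$ be a flat deformation of $X$ over $B$, and suppose that $Y_A$ is given by a Horikawa datum lifting that of $X$. We have to extend the datum, together with the identification, over $B$.

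By Proposition \ref{canonical} and relative duality, $R^1\pi_*\O_X=\O(-r)\oplus\O(-3r)$. Since $r\geq 3$, the Leray spectral sequence gives $H^1(X,\pi^*\O(2))=0$. So the fibration on $Y_A$ extends to a morphism $\pi:Y\to\PP^1_B$, which is flat by the fiberwise criterion. The sheaf $\shL=\omega_{Y/\PP^1}\otimes\pi^*\O(-r)$ extends the sheaf of the same name on $Y_A$. The direct images $\shF_n=\pi_*(\shL^{\otimes n})$, $n\geq 1$, are locally free and commute with base change. For $n\geq 2$ this holds because the first cohomology of $\shL^{\otimes n}$ vanishes on the fibers. For $n=1$ it follows by duality, because the fibers have $h^0(\O)=1$.

We now lift the coordinates. We have $\shF_1\otimes k=\O\oplus\O(2r)$, which has no first cohomology. So $y$ extends to a nowhere vanishing global section of $\shF_1$. The identification of the quotient with $\O(2r)$ extends as well. Choose liftings of $x$ and $x'$ that map to the standard local generators of $\O(2r)$. Then $x'=t^{2r}(x-\xi y)$ for a Laurent polynomial $\xi$ lifting the given one. Changing $x$ by an element of $I[t]y$ and $x'$ by an element of $I[t']y$, we achieve $\xi\in H_{2r}(B)$.

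Next, $\Sym^3(\shF_1)\subset\shF_3$ is a subbundle with quotient $\O(r)$. Lift $z$ and $z'$ to sections mapping to the standard generators, and lift $q$ to $H_r(B)$. Then $z-qy^3-t^{-r}z'$ is a \v{C}ech cocycle with values in
$$
I\otimes_k\bigl(\O(-r)\oplus\O(r)\oplus\O(3r)\oplus\O(5r)\bigr),
$$
where the summands belong to $y^3,xy^2,x^2y,x^3$. Only the first summand has nonzero first cohomology. So we can change the liftings of $z,z',q$ to make the cocycle vanish. Now (\ref{gluing}) holds over $B$.

By Nakayama's Lemma, the eleven monomials $x^jy^{6-j}$ and $zx^jy^{3-j}$ form a basis of $\shF_6$ over $B[t]$. Expressing $z^2$ in this basis gives a unique relation $\Phi$. Likewise we get a relation $\Phi'$ over $B[t']$, and uniqueness implies $\Phi'=t^{2r}\Phi$. Hence we have a Horikawa datum over $B$. Our sections define a morphism from $Y$ to the associated scheme. It is an isomorphism modulo $I$, so it is an isomorphism by flatness.
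\end{proof}

\begin{remark}
For $p\neq 2$, the components of $\Theta$ generate the ideal $\idq$. Then $R=S$ and $\xi=q=0$. So for $r\geq 3$, a special Horikawa surface in odd characteristic has only liftings of type II.
\end{remark}

\section{Frobenius and irreducible components}

From now on, $p=2$. Then the linear term of $\Theta$ vanishes over $k$, and the quadratic term becomes the Frobenius-linear operator
$$
\varphi:H_r(k)\lra H_r(k),\quad w\longmapsto \bar b_1^{-1}[\bar a_1w^2]_r.
$$
Regard $\bar a_1$ as a section of $\O_{\PP^1}(r)$. Let $s$ be the number of its distinct zeros, and put $s=0$ if $\bar a_1=0$. The general special Horikawa surface has $s=r$.

\begin{lemma}
\label{fixed}
If $s\geq 1$, the operator $\varphi$ has exactly $2^{s-1}$ fixed vectors. If $s=0$, it has only the fixed vector zero. If $s=r$, it is bijective.
\end{lemma}

\begin{proof}
The case $s=0$ is clear. Otherwise, set $a=\bar a_1/\bar b_1$ and let $D\subset\PP^1$ be its zero scheme. The sequence
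$$
0\lra\O_{\PP^1}(-r)\stackrel{a}{\lra}\O_{\PP^1}\lra\O_D\lra 0
$$
identifies $H_r(k)$ with $H^0(\O_D)/k$. Since $(aw)^2=a(aw^2)$, the operator $\varphi$ corresponds to squaring. If $u^2-u$ is a constant, then $u$ differs from an idempotent by a constant, because $k$ is algebraically closed. So the fixed vectors are the $2^s$ idempotents of $H^0(\O_D)$, taken modulo $\{0,1\}$. For $s=r$ we have $H^0(\O_D)=k^r$, on which squaring is bijective.
\end{proof}

\begin{theorem}
\label{components}
For each fixed vector $\bar w$ of $\varphi$, there is a unique $S$-algebra homomorphism $\sigma_{\bar w}:R\to S$ sending $q$ to $2w$ for some lifting $w\in H_r(S)$ of $\bar w$. These homomorphisms have the following properties.
\begin{enumerate}
\item[(i)] They are all congruent modulo two.
\item[(ii)] We have $\sigma_0(\xi)=0$. For $\bar w\neq 0$, the element $\sigma_{\bar w}(\xi)$ is four times an element that is nonzero modulo $\idm_S$.
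\item[(iii)] Suppose $s=r$. Then $R$ is reduced and free of rank $2^{r-1}$ over $S$, and the irreducible components of $\Spec(R)$ are the $2^{r-1}$ sections $\sigma_{\bar w}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider $\Psi(w)=\Theta(2w)/4$. By Proposition \ref{ring}, it has coefficients in $S$, and the terms of degree $n\geq 3$ are divisible by $2^{n-2}$. So $\Psi$ converges on all of $H_r(S)$, and
$$
\Psi(w)\equiv w+b_1^{-1}[a_1w^2]_r\mod 2.
$$
The zeros of $\Psi$ modulo $\idm_S$ are the fixed vectors of $\varphi$. The Jacobian matrix is the identity modulo two. By Hensel's Lemma, each fixed vector lifts to a unique zero $w\in H_r(S)$, and $q\mapsto 2w$ defines $\sigma_{\bar w}$. Assertion (i) is now obvious. For $\bar w=0$ we have $w=0$, hence $\sigma_0(\xi)=0$. In general, $\sigma_{\bar w}(\xi)\equiv 4b_1^{-1}w^2$ modulo eight. This gives (ii).

Suppose $s=r$, and write $q=\sum q_it^{-i}$. Modulo $\idm_S$, the initial forms of the components of $\Theta$ are linear combinations of $q_1^2,\ldots,q_{r-1}^2$. They are linearly independent, because $\varphi$ is bijective. So the components of $\Theta$ form a regular sequence in $k[[q]]$, with quotient of length $2^{r-1}$. Consequently, $R$ is finite and flat of this rank over $S$.

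By Lemma \ref{fixed}, we have $2^{r-1}$ distinct homomorphisms $R\to S$. The resulting map $R\to\prod_{\bar w}S$ is therefore bijective over the fraction field of $S$. Since $R$ is free, the map is injective, and (iii) follows.
\end{proof}

In particular, for $s=r$ the scheme $\Spec(R/2R)$ is irreducible and everywhere nonreduced, of multiplicity $2^{r-1}$.

\begin{example}
The closed fiber in Section \ref{examples} has $\bar a_1=t^m$ and $\bar b_1=1$. The zeros of $\bar a_1$ are $0$ and $\infty$, so $s=2$. The nonzero fixed vector is $\bar w=t^{-m}$, which accounts for the value $q=2t^{-m}$ on the lifting of type I.
\end{example}

\section{Liftings and topology}

A \emph{lifting} of a smooth projective surface $X$ is a smooth projective family with closed fiber $X$ over a discrete valuation ring of mixed characteristic. Its type is the type of the generic fiber.

\begin{theorem}
\label{both types}
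Let $X$ be a special Horikawa surface in characteristic two. Then $X$ has a lifting of type II over $W$, and a lifting of type I over a finite extension of $W$. A lifting of type I exists over $W$ itself if $s\geq 2$. For $r\geq 3$, this condition is also necessary.
\end{theorem}

\begin{proof}
Choose a $W$-algebra homomorphism $S\to W$. Composing it with $\sigma_0$ gives a lifting with $\xi=0$, which has type II. If $s\geq 2$, Lemma \ref{fixed} provides a fixed vector $\bar w\neq 0$. By Theorem \ref{components}, composing with $\sigma_{\bar w}$ gives a lifting with $\xi\neq 0$, which has type I.

Now let $s$ be arbitrary. By Lemma \ref{equations}, the Horikawa data defining smooth families are represented by a scheme $T$ of finite type over $W$. Let $T_1\subset T$ be the closure of the open subset where $2\xi\neq 0$. The locus $\Sigma\subset T\otimes k$ defined by $\xi=q=0$ is open in an affine space, hence irreducible, and the condition $s=r$ defines a dense open subset in it. We just saw that the closed points of this subset lie in $T_1$. Hence $\Sigma\subset T_1$.

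Choose an irreducible component of $T_1$, with reduced structure, through the point corresponding to $X$. Let $B$ be its complete local ring at this point. Some coefficient $g$ of $2\xi$ is nonzero on the component, so $g\in\idm_B$ is not a zero divisor. Hence there is a prime ideal $\mathfrak p\subset B$ with $g\notin\mathfrak p$ and $\dim(B/\mathfrak p)=1$. The ring $B/\mathfrak p$ is complete with residue field $k$, and $2$ is nonzero in it, so it is finite over $W$. Its normalization is a discrete valuation ring carrying a lifting of type I.

Finally, suppose $r\geq 3$ and $s\leq 1$. By Proposition \ref{versal} and Grothendieck's Existence Theorem, every lifting over $W$ comes from a homomorphism $R\to W$. Then $q=2w$ for a zero $w\in H_r(W)$ of $\Psi$. Its residue class is a fixed vector, hence zero by Lemma \ref{fixed}. Uniqueness in Hensel's Lemma gives $w=0$, so $\xi=0$ and the lifting has type II.
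\end{proof}

To draw topological conclusions, we need the following observation of Horikawa. I include the short argument.

\begin{lemma}
\label{parity}
Complex Horikawa surfaces of type I have odd intersection form. For $r$ even, those of type II have even intersection form.
\end{lemma}

\begin{proof}
By Theorem \ref{classification}, it suffices to treat one surface of each type. Take a smooth surface with $\xi=q=0$, and let $C$ be the curve $x=z=0$ and $F$ the fiber $t=\infty$. In the notation from the proof of Proposition \ref{canonical}, the form $x\eta$ has divisor $2C+(3r-2)F$. For $r$ even, the canonical class is thus divisible by two, and the intersection form is even by Wu's formula.

For type I, take a double covering of $\PP^1\times\PP^1$ whose branch curve has degree $6$ in $x$ and $4r$ in $t$. By Bertini's Theorem, we may choose a smooth branch curve of the form $u(x)^2+tv(t,x)=0$, with $u$ a cubic with distinct roots. The fiber $t=0$ splits into the two curves $z=\pm u(x)$. Each has canonical degree one, hence odd selfintersection.
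\end{proof}

\begin{proof}[Proof of the Theorem in the Introduction]
Restrict the family of Proposition \ref{explicit} to $e=2$ and to $e=0$. This gives two smooth projective families over $\ZZ_{(2)}$ with the same closed fiber, and with generic fibers of types I and II. The complex fibers are simply connected by Theorem \ref{classification}. For $r$ even, their intersection forms have different parity by Lemma \ref{parity}, so they are not homotopy equivalent.
\end{proof}

Let \emph{deformation equivalence over $\ZZ$} be the equivalence relation generated by being geometric fibers of a smooth proper family over a connected scheme. The ring $\ZZ_{(2)}[e]/(e^2-2e)$ has connected spectrum, so Theorem \ref{classification} and Proposition \ref{explicit} give:

\begin{corollary}
Two complex Horikawa surfaces are deformation equivalent over $\ZZ$ if and only if they have the same $K^2$.
\end{corollary}

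I close with the standard argument showing that the topological phenomenon is confined to the prime two.

\begin{proposition}
Let $Y_1,Y_2$ be smooth projective families of surfaces over discrete valuation rings contained in $\CC$, with residue characteristic $p\neq 2$. Suppose that the geometric closed fibers are isomorphic, and that both complex fibers are simply connected. Then the complex fibers are homeomorphic.
\end{proposition}

\begin{proof}
The numbers $K^2$ and $\chi(\O)$ are constant in smooth families, so the two intersection forms have the same rank and signature. Since $p\neq 2$, smooth and proper base change identifies the cohomology rings with coefficients in $\ZZ/2\ZZ$. So the forms have the same parity. These invariants classify indefinite unimodular forms, and definite intersection forms of smooth simply connected four-manifolds are diagonalizable \cite{Donaldson}. Hence the two forms are isomorphic. By Freedman \cite{Freedman}, closed smooth simply connected four-manifolds with isomorphic intersection forms are homeomorphic.
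\end{proof}

\end{document}
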